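# The mass-critical NLS at the ground state mass: sharp growth of the scattering norm and rigidity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the focusing mass-critical Schrödinger equation on $\mathbb R^d$, we show that the supremum of $\iint |u|^{2+4/d}$ over all $L^2$ solutions of mass at most $M(Q)-\delta$ equals $C_d\,\delta^{-1/2}+o(1)$, with an explicit constant $C_d$. We also prove the solitary wave conjecture in the remaining dimensions $d\ge16$: a non-scattering $L^2$ solution of mass $M(Q)$ is a soliton or a pseudoconformal transform of one. No symmetry, extra regularity or spectral hypothesis is assumed.

## 1. Introduction

We consider
$$iu_t+\Delta u+|u|^{4/d}u=0,\qquad u(0)\in L^2(\mathbb R^d),\quad d\ge1. \tag{1.1}$$
Put $p=1+4/d$ and $q=p+1$, and define
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac1q\int|u|^q,\qquad S_I(u)=\int_I\int|u|^q\,dx\,dt .$$
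We write $S(u)$ when $I$ is the maximal lifespan. This quantity is finite exactly when $u$ is global and scatters in both time directions.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. For $b\in\mathbb R$, equation (1.1) has the solution
$$U_b(t,x)=(1-bt)^{-d/2}\exp\Big(i\,\frac{t-b|x|^2/4}{1-bt}\Big)\,Q\Big(\frac{x}{1-bt}\Big),\qquad bt<1 .$$
It has mass $M(Q)$, and $S(U_b)=\infty$. The solution $U_0=e^{it}Q$ is the soliton, and the others are its pseudoconformal transforms.

### Previous results

**Below the threshold.** Dodson [D1] proved that
$$\mathcal I(\delta)=\sup\{S(u): M(u)\le M(Q)-\delta\}$$
is finite for every $\delta>0$. The proof is by contradiction and gives no rate as $\delta\to0$. Duyckaerts, Merle and Roudenko [DMR] found the asymptotics of the supremum at small mass.

For the energy-critical wave and radial Schrödinger equations, Duyckaerts and Merle [DM] showed that the analogous supremum diverges logarithmically at the threshold, and they computed the constant. Ma [Ma] did the same for the intercritical Schrödinger equations. Both proofs rest on a real unstable eigenvalue of the linearized flow, and (1.1) has none. The mass-critical case is posed as an open problem in [Ma], in the remark after the main theorem. We know of no earlier upper bound on the growth of $\mathcal I(\delta)$.

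**At the threshold.** The solitary wave conjecture states that, up to symmetries, the $U_b$ are the only non-scattering solutions of mass $M(Q)$. Merle [Me] proved it for $H^1$ solutions that blow up in finite time. Killip, Li, Visan and Zhang [KLVZ] proved it for radial $H^1$ data when $d\ge4$. Dodson [D3, D4] proved it for all $L^2$ data when $d\le15$ and left $d\ge16$ open. See [MMZ] for a recent account and for the Hartree analogue.

### New results

**Theorem 1.** *For every $d\ge1$,*
$$\mathcal I(\delta)=\frac{C_d}{\sqrt\delta}+o(1)\quad\text{as }\delta\to0^+,\qquad C_d=\frac{\pi(d+2)}4\,\|Q\|_{L^2}^2\,\big\||x|Q\big\|_{L^2}.$$
*The solution with data $(1-\delta/M(Q))^{1/2}Q$ attains the supremum up to $o(1)$.*

The error is additive, so the expansion has no constant term. In one dimension, $C_1=3^{7/4}\pi^{7/2}/(32\sqrt2)$. Together with [D1] and the small data theory, Theorem 1 gives the optimal bound
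$$S(u)\lesssim_d \frac{M(u)^{1+2/d}}{\sqrt{M(Q)-M(u)}}\qquad\text{whenever }M(u)<M(Q).$$

**Theorem 2.** *Let $d\ge1$, and let $u$ be an $L^2$ solution of (1.1) with $M(u)=M(Q)$ and $S(u)=\infty$. Then $u=U_b$ for some $b$, up to phase rotation, scaling, translations and a Galilean transformation.*

Theorem 2 is new for $d\ge16$. We prove it for all $d\ge4$ without using [D3, D4], and quote those papers for $d\le3$.

### Method

We follow the scheme of [DM]. Compactness and the threshold classification force a solution with large scattering norm to stay near the ground state. Its scattering norm is then $\int Q^q$ times the rescaled time spent there, to leading order.

In place of an unstable eigenvalue, we use a Riccati inequality for a corrected pseudoconformal parameter $B$:
$$B_s+B^2+\omega^2+c\|\varepsilon\|_{L^2}^2\le0,\qquad \omega^2\approx 4\delta/\|xQ\|_{L^2}^2 .$$
Here $\varepsilon$ is the remainder and $s$ is rescaled time. The inequality limits the time spent near $Q$ to $\pi/\omega$. The underlying formal law is classical [FP], and estimating this parameter by a virial argument goes back to Merle and Raphaël [MR]. We prove the inequality for solutions that are only in $L^2$, by combining mass conservation with a regularized virial functional in the spirit of [KMM].

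When $\delta=0$, the inequality gives decay of $\varepsilon$. As in [D4], we then show that the energy vanishes by transporting it back from late times. Instead of truncating in frequency, we use an approximate energy built from time differences. This exploits Kato's observation [K] that one time derivative replaces two space derivatives while requiring only a $C^1$ nonlinearity, and it removes the restriction on $d$.

## 2. Notation and quoted results

Write $F(z)=|z|^{p-1}z$, $(f,g)=\operatorname{Re}\int f\bar g$, $\|\cdot\|_r=\|\cdot\|_{L^r}$ and $\|\cdot\|=\|\cdot\|_2$. We split $f=f_1+if_2$ into real and imaginary parts. Set
$$\Lambda=\tfrac d2+y\cdot\nabla,\qquad \Gamma=\|yQ\|^2,\qquad S_Q=\int Q^q .$$
For $d\ge3$, let $2^*=\frac{2d}{d-2}$, $2_*=\frac{2d}{d+2}$ and $X=L^\infty_tL^2_x\cap L^2_tL^{2^*}_x$. Unless stated otherwise, constants depend only on $d$.

Let $G$ be the group of unitary maps
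$$(gf)(x)=\lambda^{-d/2}e^{i\gamma+i\xi\cdot(x-x_0)-ib|y|^2/4}f(y),\qquad y=\frac{x-x_0}\lambda ,$$
and let $G_0$ be the subgroup with $b=0$. Each element of $G_0$ extends to a symmetry of (1.1) that preserves $S$. The set $GQ=\bigcup_bG_0U_b(0)$ is invariant under the flow, and Theorem 2 asserts that $u(t)\in GQ$. Direct integration gives
$$\min\{S_{t\le0}(U_b),\,S_{t\ge0}(U_b)\}=S_Q/|b|\in(0,\infty]. \tag{2.1}$$

We use the following known facts.

**(A) The ground state** [W1, W3, Kw]. The function $Q$ and its derivatives decay exponentially, and $|\nabla Q|\lesssim Q$. We have $E(Q)=0$, $\|\nabla Q\|^2=\frac d2M(Q)$ and $S_Q=\frac{d+2}2M(Q)$.

If $f\in H^1$ and $M(f)\le M(Q)$, then $E(f)\ge0$. If $M(f)=M(Q)$ and $E(f)=0$, then $f\in G_0Q$. If $M(f_n)\to M(Q)$, $\|\nabla f_n\|=\|\nabla Q\|$ and $E(f_n)\to0$, then $f_n\to Q$ in $H^1$ up to phases and translations.

**(B) The linearization** [W2, Kw, CGNT]. Let $V_1=pQ^{p-1}$, $V_2=Q^{p-1}$, $L_j=-\Delta+1-V_j$ and $Lf=L_1f_1+iL_2f_2$. Then
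$$L_1\nabla Q=0,\quad L_1\Lambda Q=-2Q,\quad L_1Q=(1-p)Q^p,\quad L_2(yQ)=-2\nabla Q,\quad L_2(|y|^2Q)=-4\Lambda Q .$$
The operator $L_2$ is nonnegative with kernel $\mathbb RQ$. The form of $L_1$ is nonnegative on $Q^\perp$, where its null directions are $\Lambda Q$ and $\nabla Q$. Consequently, for some $c_0\in(0,1)$,
$$(Lf,f)\ge c_0\|f\|_{H^1}^2-C\big[(f_1,Q)^2+(f_1,|y|^2Q)^2+|(f_1,yQ)|^2+(f_2,Q)^2\big]. \tag{2.2}$$

**(C) Stability** [CW, KT, TVZ]. Let $v$ be a solution with $S_I(v)<\infty$, and let $t_0\in I$. If $\|u(t_0)-v(t_0)\|$ is small enough, then $u$ exists on $I$ and the Strichartz norms of $u-v$ are $O(\|u(t_0)-v(t_0)\|)$. The constants depend on $S_I(v)$. In particular, $S_{t\ge0}$ and $S_{t\le0}$ are continuous functions of the data with values in $[0,\infty]$.

**(D) Concentration compactness** [BV, TVZ, D1]. Suppose $M(u_n)\le M(Q)$ and $S(u_n)\to\infty$, where infinite values are allowed. Then, along a subsequence,
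$$u_n(0)=g_ne^{i\tau_n\Delta}\phi+o_{L^2}(1),$$
with $g_n\in G_0$, $M(\phi)=M(Q)$, and either $\tau_n\equiv0$ or $\tau_n\to\pm\infty$. This is the reduction to a single profile in the proof of [TVZ, Proposition 2.1], the critical mass being $M(Q)$ by [D1].

If $\tau_n\to+\infty$, the small data theory gives $S_{t\ge0}(u_n)\to0$, and symmetrically if $\tau_n\to-\infty$. Hence, **if $S_{t\ge0}(u_n)$ and $S_{t\le0}(u_n)$ are both bounded away from zero, then $g_n^{-1}u_n(0)\to\phi$ in $L^2$.**

**(E) Sequential convergence** [D2, Theorem 2]. Let $d\ge2$, $M(u)=M(Q)$ and $S_{t\ge0}(u)=\infty$, and let $T_+$ be the forward maximal time. Then $\operatorname{dist}_{L^2}(u(t_n),G_0Q)\to0$ for some sequence $t_n\to T_+$.

## 3. Modulation

Every $f$ close enough to $GQ$ in $L^2$ can be written uniquely as $f=g(Q+\varepsilon)$, with $g\in G$, $\varepsilon$ small, and
$$(\varepsilon_1,|y|^2Q)=(\varepsilon_2,Q)=(\varepsilon_2,\Lambda Q)=0,\qquad(\varepsilon_1,yQ)=(\varepsilon_2,\nabla Q)=0. \tag{3.1}$$

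Indeed, the tangent space of $GQ$ at $Q$ is spanned by $\Lambda Q$, $\nabla Q$, $iQ$, $iyQ$ and $i|y|^2Q$. The conditions (3.1) are nondegenerate on this space, by parity and the identities
$$(Q,\Lambda Q)=0,\qquad(|y|^2Q,\Lambda Q)=-\Gamma,\qquad(y_jQ,\partial_kQ)=-\tfrac12\delta_{jk}M(Q).$$
So the implicit function theorem applies near $Q$, and $G$ transports the decomposition along the orbit. Uniqueness is global because $g_nQ\to Q$ forces $g_n\to1$, as one sees by comparing first moduli and then phases. If $\|f-g'Q\|$ is small, then $\|\varepsilon\|$ and the distance from $g'^{-1}g$ to the identity are $O(\|f-g'Q\|)$.

Let $\eta>0$ be a small constant depending only on $d$. We call a solution $u$ **trapped** on an interval if, there,
$$u(t)=g(t)(Q+\varepsilon(t))\quad\text{with}\quad\|\varepsilon\|+|b|\le\eta .$$
We use the rescaled time $ds=dt/\lambda^2$. The quantities $\varepsilon$, $b$ and $ds$ are unchanged by the symmetries coming from $G_0$.

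**Lemma 3.** *Let $u$ be trapped on an $s$-interval $I$. Let $s\in I$ and $I'=I\cap[s-1,s+1]$. Then*
$$\sup_{I'}\|\varepsilon\|+\|\varepsilon\|_{L^q(I'\times\mathbb R^d)}\lesssim\|\varepsilon(s)\| .$$
*If $d\ge3$, the same bound holds for $\|\varepsilon\|_{L^2(I';L^{2^*})}$.*

*Proof.* By symmetry, assume that $s$ corresponds to $t=0$ and that $u(0)=e^{-ib|x|^2/4}(Q+\varepsilon(s))$. By (C), the Strichartz norms of $u-U_b$ on $|t|\le2$ are $O(\|\varepsilon(s)\|)$. Hence the parameters of $u(t)$ are within $O(\|\varepsilon(s)\|)$ of those of $U_b(t)$, and the bounds follow on $|t|\le2$. There $\lambda=1+O(\eta)$, so this interval covers $I'$. ∎

In the rest of this section and in Section 4, $u$ is trapped and $M(u)=M(Q)-\delta$ with $\delta\ge0$. Mass conservation reads
$$2(\varepsilon_1,Q)=-\delta-\|\varepsilon\|^2. \tag{3.2}$$
In particular $\delta\lesssim\|\varepsilon\|$.

The parameters are locally absolutely continuous, because $u\in W^{1,1}_{t,\rm loc}H^{-2}$ and the test functions in (3.1) are Schwartz. For any $v(s,y)$, the chain rule gives
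$$(i\partial_t+\Delta)(gv)+F(gv)=\lambda^{-2}g\big[iv_s+\Delta v-v+F(v)-\mathcal Mv\big]. \tag{3.3}$$
Here $\mathcal M$ is the symmetric operator
$$\mathcal M=m_0+im_1\Lambda+im_2\cdot\nabla+m_3\cdot y+\tfrac14m_4|y|^2,$$
with coefficients
$$m_0=\gamma_s-1-\xi\cdot\partial_sx_0+\lambda^2|\xi|^2,\qquad m_1=\frac{\lambda_s}\lambda+b,\qquad m_2=\frac{\partial_sx_0}\lambda-2\lambda\xi,$$
$$m_3=\lambda\xi_s+\tfrac12bm_2,\qquad m_4=-b_s-b^2+2bm_1 .$$
Therefore
$$i\varepsilon_s=L\varepsilon-\mathcal N+\mathcal M(Q+\varepsilon),\qquad \mathcal N=F(Q+\varepsilon)-F(Q)-F'(Q)\varepsilon. \tag{3.4}$$

Let $\nu=1/d$. Treating $|\varepsilon|\le Q/2$ and $|\varepsilon|>Q/2$ separately, we obtain
$$|\mathcal N|\lesssim(Q+|\varepsilon|)^{p-2}|\varepsilon|^2, \tag{3.5}$$
$$\Big|\operatorname{Re}\mathcal N-\tfrac{p-1}2Q^{p-2}(p\varepsilon_1^2+\varepsilon_2^2)\Big|\lesssim Q^{p-2-\nu}|\varepsilon|^{2+\nu}+\mathbf 1_{p>2}|\varepsilon|^p. \tag{3.6}$$
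We measure higher order errors by
$$e=n^{2+\nu}+n^q,\qquad\text{where } n=\|\varepsilon\|+\|\varepsilon\|_q .$$
Then $n^r\le e$ for $2+\nu\le r\le q$. When $p>2$, that is when $d\le3$, this range contains $r=p$ and $r=3$.

Pair (3.4) with each $Z$ in the table below. By (3.1) we have $(i\varepsilon,Z)=0$, so
$$(\mathcal MQ,Z)=-(\varepsilon,LZ)+(\mathcal N,Z)-(\varepsilon,\mathcal MZ).$$

| $Z$ | $(\mathcal MQ,Z)$ | $-(\varepsilon,LZ)$ |
|---|---|---|
| $Q$ | $m_0M(Q)+m_4\Gamma/4$ | $(p-1)(\varepsilon_1,Q^p)$ |
| $i\lvert y\rvert^2Q$ | $-m_1\Gamma$ | $0$ |
| $iyQ$ | $-m_2M(Q)/2$ | $0$ |
| $\nabla Q$ | $-m_3M(Q)/2$ | $0$ |
| $\Lambda Q$ | $-m_4\Gamma/4$ | $-\delta-\lVert\varepsilon\rVert^2$ |

Since $|Z|\lesssim\langle y\rangle^2Q$, estimate (3.5) gives $|(\mathcal N,Z)|\lesssim\|\varepsilon\|^2+\mathbf 1_{p>2}\,e$. Also $|(\varepsilon,\mathcal MZ)|\lesssim|m|\|\varepsilon\|$. It follows that
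$$|m|\lesssim\|\varepsilon\|+e,\qquad|m_1|+|m_2|+|m_3|\lesssim\|\varepsilon\|^2+e,\qquad|m_4|\lesssim\delta+\|\varepsilon\|^2+e, \tag{3.7}$$
and **the terms $e$ can be omitted when $d\ge4$.**

We need the last row of the table to second order. We have
$$\tfrac{p-1}2Q^{p-2}\Lambda Q=V_2+\tfrac12y\cdot\nabla V_2,$$
and $Q^{p-2-\nu}\Lambda Q$ is bounded because $p-1>\nu$. So (3.6) yields
$$\frac\Gamma4m_4=\delta+\mathfrak q(\varepsilon)+(\varepsilon,\mathcal M\Lambda Q)+O(e), \tag{3.8}$$
where
$$\mathfrak q(\varepsilon)=\|\varepsilon\|^2-\sum_{j=1}^2\int\big(V_j+\tfrac12y\cdot\nabla V_j\big)\varepsilon_j^2 .$$

## 4. The Riccati inequality

Formally, $\mathfrak q(\varepsilon)+(L\varepsilon,\Lambda\varepsilon)=(L\varepsilon,\varepsilon)$, which is coercive. We replace $\Lambda$ by a bounded operator in a way that keeps the coercivity.

Fix $\vartheta\in C_c^\infty$ with $0\le\vartheta\le1$ and $\vartheta=1$ on the unit ball. For large $R$, set
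$$a(y)=\frac{y}{\langle y/R\rangle}\,\vartheta\Big(\frac y{R^4}\Big),\qquad \Lambda_a=a\cdot\nabla+\tfrac12\operatorname{div}a,$$
$$\Pi=(1-R^{-2}\Delta)^{-1/2},\qquad A=\Pi\Lambda_a\Pi .$$
The operator $A$ is real and antisymmetric. It satisfies $\|\langle y\rangle^2A\varepsilon\|_{H^1}\lesssim_R\|\varepsilon\|$, and $AQ\to\Lambda Q$ in $L^2$ as $R\to\infty$.

With $f=\Pi\varepsilon$, integration by parts gives
$$(L\varepsilon,A\varepsilon)=\operatorname{Re}\sum_{k,l}\int\partial_ka_l\,\partial_kf\,\partial_l\bar f-\frac14\int(\Delta\operatorname{div}a)|f|^2-\sum_j(\Pi(V_j\varepsilon_j),\Lambda_af_j). \tag{4.1}$$
We use the right side as the definition of the left side for $\varepsilon\in L^2$.

**Lemma 4.** *There are $c_1,C>0$ such that, for all large $R$ and all $\varepsilon\in L^2$ satisfying (3.1),*
$$\mathfrak q(\varepsilon)+(L\varepsilon,A\varepsilon)\ge c_1\|\varepsilon\|^2-C(\varepsilon_1,Q)^2 .$$

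*Proof.* All constants in this proof are independent of $R$. Let
$$\chi=\langle y/R\rangle^{-3/2},\qquad Y=\|\varepsilon\|+\|\chi\nabla f\| .$$
Note that $\|f\|\le\|\varepsilon\|$, $\|\nabla f\|\le R\|\varepsilon\|$ and $\chi\ge\langle y\rangle^{-2}$.

*Kinetic terms.* The Jacobian matrix of $y/\langle y/R\rangle$ is at least $\chi^2$ as a quadratic form. Hence $Da\ge\chi^2-CR^{-3}$. Also $|\Delta\operatorname{div}a|\lesssim R^{-2}$. So the first two terms of (4.1) sum to at least $\|\chi\nabla f\|^2-CR^{-1}\|\varepsilon\|^2$.

*Potential terms.* The operator $\Pi$ is convolution with $R^d\kappa(R\,\cdot)$, where the Bessel kernel $\kappa\ge0$ has finite moments of all orders. We have
$$\langle y\rangle^3|V_j(y)-V_j(y')|\lesssim|y-y'|\langle y-y'\rangle^3 ,$$
so Young's inequality gives $\|\langle y\rangle^3[\Pi,V_j]\varepsilon_j\|\lesssim R^{-1}\|\varepsilon\|$. Moreover, $\|\langle y\rangle^{-3}\Lambda_af\|\lesssim Y$ and $|a-y|\lesssim R^{-2}|y|^3$. Thus
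$$-(\Pi(V_j\varepsilon_j),\Lambda_af_j)=-(V_jf_j,\Lambda_af_j)+O(R^{-1}Y^2)=\frac12\int(y\cdot\nabla V_j)f_j^2+O(R^{-1}Y^2).$$

*Replacing $\varepsilon$ by $f$.* We have $\varepsilon-f=R^{-1}T\cdot\nabla f$, where $T$ is the Fourier multiplier with symbol
$$-i\,\frac{\xi'/R}{1+\langle\xi'/R\rangle}.$$
This symbol and its derivatives are bounded uniformly in $R\ge1$. So $T$ is uniformly bounded on $L^2(\langle y\rangle^{-4}dy)$, and $\|\langle y\rangle^{-2}(\varepsilon-f)\|\lesssim R^{-1}Y$. We may therefore replace $\varepsilon$ by $f$ in the potential part of $\mathfrak q$, at a cost $O(R^{-1}Y^2)$.

*Conclusion.* Let $\varphi=\chi f$. Using the three estimates above, and then $|\nabla\chi|+(1-\chi^2)V_j\lesssim R^{-1}$, we get
$$\begin{aligned}\mathfrak q(\varepsilon)+(L\varepsilon,A\varepsilon)&\ge\|\varepsilon\|^2+\|\chi\nabla f\|^2-\sum_j\int V_jf_j^2-CR^{-1}Y^2\\&\ge\|\varepsilon\|^2-\|\varphi\|^2+(L\varphi,\varphi)-CR^{-1}Y^2 .\end{aligned}$$
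For a Schwartz function $Z$ we have $|(\varphi-\varepsilon,Z)|\lesssim_ZR^{-1}\|\varepsilon\|$. Apply (2.2) to $\varphi$, and use (3.1) and $\|\varphi\|\le\|\varepsilon\|$. The last line is then at least
$$c_0\big(\|\varepsilon\|^2+\|\nabla\varphi\|^2\big)-C(\varepsilon_1,Q)^2-CR^{-1}Y^2 .$$
Since $Y^2\lesssim\|\varepsilon\|^2+\|\nabla\varphi\|^2$, the lemma follows for large $R$. ∎

**Proposition 5.** *Let $d\ge1$, and let $u$ be trapped, with mass $M(Q)-\delta$ and $\delta\ge0$. There is a locally absolutely continuous function $B=b+O(\|\varepsilon\|^2)$ such that, almost everywhere,*
$$B_s+B^2+\omega^2+c\|\varepsilon\|^2\le0,\qquad\text{where }\ \omega^2=\frac{4\delta}\Gamma-C\delta^2\ge0. \tag{4.2}$$

*Proof.* Let $J=\frac12(i\varepsilon,A\varepsilon)$. By (3.4),
$$J_s=(L\varepsilon,A\varepsilon)-(\mathcal N,A\varepsilon)-(\varepsilon,A\mathcal MQ)+(\varepsilon,\mathcal MA\varepsilon).$$
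To justify this, note that $J=\frac12(if,\Lambda_af)$, with $f\in C_sH^1$ and $if_s+\Delta f\in L^1_{s,\rm loc}L^2_{y,\rm loc}$. Since $a\in C_c^\infty$, the identity follows by mollifying $f$ in $y$.

Adding (3.8), we obtain
$$\frac\Gamma4m_4+J_s=\delta+\big[\mathfrak q(\varepsilon)+(L\varepsilon,A\varepsilon)\big]+(\varepsilon,\mathcal M\Lambda Q-A\mathcal MQ)+(\varepsilon,\mathcal MA\varepsilon)-(\mathcal N,A\varepsilon)+O(e).$$

The contribution of $m_0$ to the third term on the right is $m_0(\varepsilon,\Lambda Q-AQ)$. By (3.7), we can fix $R$ so large that its absolute value is at most $\frac14c_1\|\varepsilon\|^2+Ce$. From now on, constants may depend on this $R$.

The rest of the third term, and the fourth term, are $O(\|\varepsilon\|(\delta+\|\varepsilon\|^2+e))$ by (3.7). So they are bounded by $\frac14c_1\|\varepsilon\|^2+C\delta^2+Ce$.

By (3.5), $|\mathcal N|\lesssim|\varepsilon|^p+\mathbf 1_{p>2}|\varepsilon|^2$. Also $\|A\varepsilon\|_r\lesssim\|\varepsilon\|$ for $2\le r\le q$. Hence $(\mathcal N,A\varepsilon)=O(e)$.

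Now apply Lemma 4 and (3.2), and insert the definition of $m_4$. Since $|bm_1|\lesssim\eta(\|\varepsilon\|^2+e)$, for small $\eta$ we get
$$\Big(b-\frac4\Gamma J\Big)_s+b^2+\frac{4\delta}\Gamma+2c\|\varepsilon\|^2\le C\delta^2+C'e .$$

It remains to remove $e$, which is small only on average. Extend $e$ by zero outside the interval, and let
$$\tilde e(s)=\int_{s-1}^s(\tau-s+1)e(\tau)\,d\tau,\qquad\text{so that}\qquad\tilde e_s=e-\int_{s-1}^se .$$
Lemma 3 gives $0\le\tilde e\le\int_{s-1}^se\lesssim\|\varepsilon(s)\|^{2+\nu}$. Set $B=b-\frac4\Gamma J-C'\tilde e$. Then $B^2-b^2=O(\eta\|\varepsilon\|^2)$, and (4.2) follows for small $\eta$. Finally, $\omega^2\ge0$ because $\delta\lesssim\eta$. ∎

## 5. Proof of Theorem 2

Throughout this section $d\ge4$, so $1<p\le2$. We need a version of the local smoothing estimate with a moving center.

**Lemma 6.** *Let $x_0:I\to\mathbb R^d$ be Lipschitz with $|\dot x_0|\le\mu$, and let $\rho=(\mu^{-2}+|x-x_0(t)|^2)^{-1/2}$. Suppose $z\in C(I;L^2)$ has Fourier support in $\{|\xi'|\ge K\}$, where $K\ge10\sqrt d\,\mu$. Then, for any $t_*\in I$,*
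$$\|z\|_X+(K/\mu)^{1/2}\|\rho z\|_{L^2_{t,x}}\lesssim\|z(t_*)\|+\|(i\partial_t+\Delta)z\|_{L^2_tL^{2_*}_x}.$$

*Proof.* The bound in $X$ is the endpoint Strichartz estimate [KT]. For the other bound, rescale so that $\mu=1$. Use a smooth conical partition of unity in frequency, whose pieces are bounded on $L^{2_*}$. After a rotation, we may assume that $\hat z$ is supported in $\{\xi'_1\ge K'\}$, with $K'=K/(2\sqrt d)$. By mollifying, we may assume that $z$ is smooth in $x$.

Let $\sigma=x_1-x_{0,1}(t)$ and
$$\Psi=\frac1{\sigma+i}=-i\int_0^\infty e^{i\tau\sigma-\tau}\,d\tau .$$
Then $\Psi z$ also has Fourier support in $\{\xi_1'\ge K'\}$. Since $|\partial_1\Psi|\le|\Psi|$, it follows that
$$\int|\Psi|^2\operatorname{Im}(\bar z\,\partial_1z)\ge(K'-1)\|\Psi z\|^2 .$$
Therefore
$$\frac d{dt}\int\arctan(\sigma)|z|^2\ge(2K'-3)\|\Psi z\|^2-\pi\int|z|\,|(i\partial_t+\Delta)z| .$$
Integrate in time, and use the bound in $X$ together with $|\Psi|\ge\rho$. ∎

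**Proposition 7.** *Suppose $M(u)=M(Q)$, $S_{t\ge0}(u)=\infty$, and $u$ is trapped on $[0,T_+)$. Then $u(t)\in GQ$.*

*Proof.* It suffices to prove the conclusion at one time.

**Step 1: decay.** Normalize so that $s=1$, $\lambda=1$ and $\xi=0$ at $t=0$. By Lemma 3, each unit interval in $s$ contributes $O(1)$ to $S(u)$. So $s$ ranges over $[1,\infty)$.

Apply (4.2) with $\omega=0$. If $B$ were ever negative, it would tend to $-\infty$ in finite time. Hence $B\ge0$, and comparison with the solution $1/s$ of $B_s=-B^2$ gives $B\le1/s$. Integrating (4.2), and using Lemma 3 and (3.7), we get
$$\int_s^\infty\|\varepsilon\|^2+\|\varepsilon(s)\|^2+|b|+|m_1|+|m_2|\lesssim\frac1s. \tag{5.1}$$
We have $\lambda_s/\lambda=-B+O(\|\varepsilon\|^2)$, so
$$\frac s{s'}\lesssim\frac{\lambda(s')}{\lambda(s)}\lesssim1\qquad\text{for }1\le s\le s'. \tag{5.2}$$
Next, $|\xi_s|\lesssim\lambda^{-1}\|\varepsilon\|^2\lesssim s\|\varepsilon\|^2$. Summing (5.1) over dyadic intervals gives $|\xi(s)|\lesssim\log(2s)$.

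We may assume that $T_+=\infty$. Indeed, if $T_+<\infty$, consider the solution
$$\tilde u(\tau,x)=\tau^{-d/2}e^{i|x|^2/(4\tau)}u(T_+-1/\tau,\,x/\tau).$$
It is forward global and has infinite forward scattering norm. It has the same remainder $\varepsilon$, and $\tilde b=b-\lambda^2/(T_+-t)$. By (5.2), $T_+-t=\int_s^\infty\lambda^2\gtrsim s\lambda^2$. So $\tilde b\to0$, and $\tilde u$ is trapped at late times. The conclusion for $\tilde u$ implies the conclusion for $u$.

After moving the initial time forward and normalizing again, we may also assume that $t=0$ is a Lebesgue point of $t\mapsto\|u(t)\|_q^q$.

**Step 2: choice of scales.** Since $\int_1^\infty\lambda^2ds=T_+=\infty$, there are arbitrarily large $N$ with $\lambda(N)^{-1}\le N^{1/2}\log N$. All limits below are taken along such $N$.

Put $s_0=1$ and $s_1=N^{2/5}$. By (5.1), we can choose $s_2\in[N/2,N-1]$ with $\|\varepsilon(s_2)\|\lesssim1/N$. Let $0=t_0<t_1<t_2$ be the corresponding times.

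Let $u_0=u(0)$. Apply a Galilean transformation so that $\xi(s_2)=0$, and keep the name $u$. Now $u(0)=e^{i\xi_N\cdot x}u_0$ for some $\xi_N$. For $s\le N$, with dots denoting $t$-derivatives, (5.1) and (5.2) give
$$|\xi|\lesssim\log N,\qquad|\dot\lambda|=\lambda^{-1}|m_1-b|\lesssim1,\qquad|\dot x_0|=|2\xi+\lambda^{-1}m_2|\lesssim\log N. \tag{5.3}$$

Set
$$h=N^{-9/5},\qquad\mu_1=N^{2/5},\quad\alpha_1=1,\qquad\mu_2=N^{1/2}\log N,\quad\alpha_2=N^{-1/5}.$$
These numbers satisfy
$$h\mu_j^2\le N^{-4/5}\log^2N,\qquad h\mu_j^2\alpha_j\le N^{-1}\log^2N. \tag{5.4}$$

Let $I_j=[t_{j-1},t_j]$ and $I_j^+=[t_{j-1},t_j+h]$. By (5.2), $\lambda^{-1}\lesssim\mu_j$ for $s\le s_j+1$, and by (5.4) this range of $s$ covers $I_j^+$. Write
$$u=W+w,\qquad W=g(t)Q,\qquad \mathcal R=(i\partial_t+\Delta)W+F(W).$$
By (3.3), $\mathcal R=-\lambda^{-2}g\mathcal MQ$. Lemma 3, (5.1) and the bound $|m|\lesssim\|\varepsilon\|$ give, on $I_j^+$,
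$$\|w\|_X\lesssim\alpha_j,\qquad\|\nabla^k\mathcal R\|_{L^2_tL^{2_*}_x}\lesssim_k\mu_j^k\alpha_j,\qquad\|\mathcal R\|_{L^\infty_tL^2_x}\lesssim\mu_j^2\alpha_j. \tag{5.5}$$
The equation for $W$, the bounds (5.3), and $|\nabla Q|+|\Delta Q|\lesssim Q$ also give
$$|\partial_tW|\lesssim\mu_j^2\langle y\rangle^2|W|,\qquad\big|\partial_t|W|\big|\lesssim\mu_j(\langle y\rangle+\log N)|W|. \tag{5.6}$$

**Step 3: time differences.** Let $0<h'\le h$ and $z(t)=w(t+h')-w(t)$. We claim that
$$\|z\|_{X([0,t_2])}\lesssim N^{-19/20}. \tag{5.7}$$

The function $w$ solves
$$(i\partial_t+\Delta)w=-H(W,w)-\mathcal R,\qquad H(W,w)=F(W+w)-F(W).$$
Work on $I_j$, and let $K=N^{1/100}\mu_j$. Split $z=z_{\rm lo}+z_{\rm hi}$, where $z_{\rm lo}=P_{\le K}z$ and the smooth frequency cutoff $P_{\le K}$ equals one on $\{|\xi'|\le K\}$.

*Low frequencies.* We have $|H|\lesssim(|W|+|w|)^{4/d}|w|$, and the first factor is bounded in $L^{d/2}_x$. Hence
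$$\|H\|_{L^2_tL^{2_*}_x}+\|H\|_{L^\infty_tL^{2/p}_x}\lesssim\alpha_j .$$
By Bernstein's inequality, $P_{\le K}$ maps $L^{2_*}$ to $L^{2^*}$, and $L^{2/p}$ to $L^2$, with norm $O(K^2)$. The equation for $w$ and (5.5) therefore give
$$\|z_{\rm lo}\|_{X(I_j)}\le h\|P_{\le K}\partial_tw\|_{X(I_j^+)}\lesssim hK^2\alpha_j\lesssim N^{-19/20}.$$

*High frequencies.* Since $1<p\le2$, all complex numbers $W,w$ satisfy
$$|F'(W+w)-F'(W)|\,|W|\lesssim|W|^{p-1}|w| .$$
This follows by treating $|w|\le|W|/2$ and $|w|>|W|/2$ separately. To estimate the increment of $H$, vary first $w$ and then $W$, and use (5.6). This gives
$$\begin{aligned}|H(t+h')-H(t)|\lesssim{}&\big(|W(t)|+|w(t)|+|w(t+h')|\big)^{4/d}|z(t)|\\&+\mu_j^2|w(t+h')|\int_t^{t+h'}\big(\langle y\rangle^2|W|^{4/d}\big)(\tau)\,d\tau .\end{aligned}$$
The norms $\|\langle y\rangle^2|W|^{4/d}\|_{d/2}$ and $\||W|^{2/d}\|_d$ are constants. Also $|W|^{2/d}\lesssim\rho$, where $\rho$ is the weight of Lemma 6 with $\mu=\mu_j$. By Hölder's inequality,
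$$\|H(\cdot+h')-H\|_{L^2_tL^{2_*}_x}\lesssim\|\rho z_{\rm hi}\|_{L^2_{t,x}}+\eta^{4/d}\|z_{\rm hi}\|_X+\|z_{\rm lo}\|_X+h\mu_j^2\alpha_j .$$
Taking $k=100$ in (5.5) gives $\|(1-P_{\le K})\mathcal R\|_{L^2_tL^{2_*}_x}\lesssim N^{-1}$.

Apply Lemma 6 to $z_{\rm hi}$ with $t_*=t_j$. The two terms containing $z_{\rm hi}$ are finite. They can be absorbed, because $K/\mu_j\to\infty$ and $\eta$ is small. Thus
$$\|z\|_{X(I_j)}\lesssim\|z(t_j)\|+N^{-19/20}.$$
By Lemma 3, $\|z(t_2)\|\lesssim1/N$. Taking $j=2$ and then $j=1$ proves (5.7).

**Step 4: an almost conserved quantity.** Write $u_h(t)=u(t+h)$, and define
$$\mathcal E(t)=-\operatorname{Im}\int u_h\bar u\,dx+\frac{p-1}{p+1}\int_t^{t+h}\|u(\tau)\|_q^q\,d\tau .$$
For a smooth solution, $\mathcal E/(2h)$ tends to the energy as $h\to0$. We claim that
$$\mathcal E(t_2)-\mathcal E(0)=o(h). \tag{5.8}$$

Let $r_0=|u|$, $r_1=|u_h|$ and $r=r_0+r_1$. Both $u$ and $u_h$ solve (1.1), so
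$$\frac d{dt}\int u_h\bar u=i\int(r_1^{p-1}-r_0^{p-1})u_h\bar u .$$
Hence $\mathcal E'=\int\mathcal T\,dx$, where
$$\mathcal T=(p-1)\int_{r_0}^{r_1}(\tau^2-r_0r_1)\tau^{p-2}d\tau+(r_1^{p-1}-r_0^{p-1})\big(r_0r_1-\operatorname{Re}(u_h\bar u)\big).$$
We have $\int_{r_0}^{r_1}(\tau^2-r_0r_1)\,d\tau=\frac13(r_1-r_0)^3$. So the first term of $\mathcal T$ is $O(r^{p-2}|r_1-r_0|^3)$ when $r_0$ and $r_1$ are comparable, and this bound is immediate otherwise. Also $0\le r_0r_1-\operatorname{Re}(u_h\bar u)\le\frac12|u_h-u|^2$. Therefore
$$|\mathcal T|\lesssim r^{p-2}\,|r_1-r_0|\,|u_h-u|^2. \tag{5.9}$$

For $t\in I_j$, define $\zeta=W(t+h)/W(t)$ where $|y|\le\log^2N$, and $\zeta=1$ elsewhere. By (5.3), during $[t,t+h]$ both $\lambda$ and $x_0$ change by $o(\lambda)$. So (5.6) gives
$$|\zeta-1|\le\theta:=Ch\mu_j^2\log^4N,\qquad\big||\zeta|-1\big|\le\theta':=Ch\mu_j\log^2N .$$
Taking $h'=h$ in the definition of $z$, put
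$$\psi=u_h-\zeta u=z+(1-\zeta)w+\big(W(t+h)-\zeta W(t)\big).$$
The last term is supported in $\{|y|>\log^2N\}$. By the decay of $Q$, its $L^2_tL^{2^*}_x$ norm is $O(N^{1/2}e^{-c\log^2N})$. So (5.4), (5.5) and (5.7) give $\|\psi\|_{L^2_tL^{2^*}_x}\lesssim N^{-19/20}$.

We have $|u_h-u|\le\theta r+|\psi|$ and $|r_1-r_0|\le\min(r,\,\theta'r+|\psi|)$. Inserting these bounds in (5.9),
$$|\mathcal T|\lesssim r^{p-1}|\psi|^2+\theta^2r^p(\theta'r+|\psi|)\lesssim r^{4/d}|\psi|^2+(\theta^2\theta'+\theta^4)r^q .$$
Now $\|r^{4/d}\|_{d/2}\lesssim1$, and $\iint r^q\lesssim N$ by Lemma 3. Hence
$$\int_0^{t_2}\!\!\int|\mathcal T|\lesssim N^{-19/10}+hN^{-1/10}\log^{15}N+N^{-11/5}\log^{24}N=o(h).$$
This proves (5.8).

**Step 5: the value at $t_2$.** Since $\xi(s_2)=0$, scaling, translation and phase rotation turn $u(t_2+\cdot)$ into a solution
$$v(\tau)=e^{i\tau}(Q+f(\tau)),\qquad\|f(0)\|\lesssim\|\varepsilon(s_2)\|+|b(s_2)|\lesssim1/N .$$
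The value of $\mathcal E$ is unchanged if the step $h$ is replaced by
$$k=h\lambda(s_2)^{-2}\lesssim N^{-4/5}\log^2N .$$

By (C), $f$ is $O(1/N)$ in $L^\infty_\tau L^2_x\cap L^q_{\tau,x}$ on $[0,1]$. Mass conservation gives $(f_1,Q)=O(N^{-2})$. The function $f$ solves (3.4) with $\mathcal M=0$. Pairing that equation with $Q$ and using (3.5), we get
$$(f_2(k)-f_2(0),Q)=\Upsilon+O(N^{-2}),\qquad\Upsilon:=(p-1)\int_0^k(f_1,Q^p)\,d\tau=O(k/N).$$
Since $\frac{p-1}{p+1}S_Q=M(Q)$, it follows that
$$\int v(k)\overline{v(0)}=e^{ik}\big(M(Q)+i\Upsilon\big)+O(N^{-2}),\qquad\frac{p-1}{p+1}\int_0^k\|v\|_q^q=kM(Q)+\Upsilon+O(N^{-2}).$$
Therefore
$$\mathcal E(t_2)=(k-\sin k)M(Q)+(1-\cos k)\Upsilon+O(N^{-2})=O(k^3+N^{-2})=o(h).$$
By (5.8), $\mathcal E(0)=o(h)$.

**Step 6: the data has zero energy.** Let $u^\flat$ and $F^\flat$ be the averages of $u$ and $F(u)$ over $t\in[0,h]$. Then
$$-\Delta u^\flat=ih^{-1}(u(h)-u(0))+F^\flat\in L^2+L^{q'}\subset H^{-1},$$
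so $u^\flat\in H^1$. By (5.6) and (5.7),
$$\sup_{0\le t\le h}\|u(t)-u(0)\|^2\lesssim N^{-19/10}=o(h).$$

Pair the equation for $u^\flat$ with $u^\flat$. In the first term on the right we can replace $u^\flat$ by $u(0)$, with error $o(1)$. In the second we use the inequalities of Hölder and Jensen. Since $\mathcal E(0)=o(h)$, we obtain
$$\begin{aligned}\|\nabla u^\flat\|^2&\le-\frac1h\operatorname{Im}\int u(h)\overline{u(0)}+\frac1h\int_0^h\|u\|_q^q+o(1)\\&=\frac2{qh}\int_0^h\|u\|_q^q+o(1)=\frac2q\|u_0\|_q^q+o(1).\end{aligned}$$
The last equality holds because $\|u(t)\|_q$ is Galilean invariant and $0$ is a Lebesgue point.

Thus $u^\flat$ is bounded in $H^1$, while $\|u^\flat-e^{i\xi_N\cdot x}u_0\|\to0$. Taking Fourier transforms shows that $\xi_N$ is bounded. Pass to a subsequence with $\xi_N\to\xi_*$. By weak lower semicontinuity, $e^{i\xi_*\cdot x}u_0$ belongs to $H^1$ and has nonpositive energy. Its mass is $M(Q)$, so (A) gives $u_0\in G_0Q$. ∎

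**Proof of Theorem 2.** For $d\le3$ we quote [D3, D4]. For $d\ge4$ we reduce to Proposition 7 by the argument used in those papers.

By time reversal, assume $S_{t\ge0}(u)=\infty$. Let $D_u(t)=\operatorname{dist}(u(t),G_0Q)$. When $D_u$ is small we have $\|\varepsilon\|+|b|\lesssim D_u$. So we can fix $\eta'>0$ such that $D_u\le\eta'$ implies trapping. If $D_u\le\eta'$ for all $t$ near $T_+$, Proposition 7 finishes the proof.

Otherwise, (E) and continuity give times $t_n'<t_n$, with $t_n'\to T_+$, such that
$$D_u(t_n')=\eta',\qquad D_u\le\eta'\text{ on }[t_n',t_n],\qquad D_u(t_n)\to0 .$$
By (D), along a subsequence and up to $G_0$, $u(t_n')$ converges to the data of a solution $v$ of mass $M(Q)$. We have $D_v(0)=\eta'$, and (C) gives $S_{t\le0}(v)=S_{t\ge0}(v)=\infty$.

Let $\tau_n>0$ be the rescaled time corresponding to $t_n$. If a subsequence of $\tau_n$ converged to some $\tau<T_+(v)$, then (C) would give $D_v(\tau)=0$. Then $v$ would be a soliton, contradicting $D_v(0)=\eta'$.

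So (C) gives $D_v\le\eta'$ on all of $[0,T_+(v))$. By Proposition 7, $v(0)\in G_0U_b(0)$ for some $b$. By (2.1), $b=0$. This again contradicts $D_v(0)=\eta'$. ∎

## 6. Proof of Theorem 1

Now let $d\ge1$. By (A), $C_d=\frac\pi2S_Q\sqrt\Gamma$.

### Upper bound

Let $M(u_n)=M(Q)-\delta_n$ with $\delta_n>0$, and suppose $S(u_n)\to\infty$. Then $\delta_n\to0$ by [D1]. It suffices to show that
$$\limsup_{n\to\infty}\big(S(u_n)-C_d\delta_n^{-1/2}\big)\le0. \tag{6.1}$$

Fix $\beta\in(0,\eta/2)$. For large $n$, choose $t_n^-<t_n^+$ with
$$S_{t\le t_n^-}(u_n)=S_{t\ge t_n^+}(u_n)=S_Q/\beta ,$$
and let $I_n=[t_n^-,t_n^+]$.

Take any times $t_n\in I_n$. By (D), along a subsequence and up to $G_0$, $u_n(t_n)$ converges to the data of a solution $v$ of mass $M(Q)$. By (C), $S(v)=\infty$, and both one-sided scattering norms of $v$ are at least $S_Q/\beta$. Theorem 2 and (2.1) show that $v(0)\in G_0U_b(0)$ with $|b|\le\beta$.

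Since the $t_n$ were arbitrary, $u_n$ is trapped on $I_n$ for large $n$, with
$$\sup_{I_n}\|\varepsilon\|\to0,\qquad\limsup_{n\to\infty}\,\sup_{I_n}|b|\le\beta .$$
So the function $B$ of Proposition 5 satisfies $|B|\le\beta_n$ on $I_n$, for some sequence $\beta_n\to\beta$.

We have $\|Q+\varepsilon\|_q^q\le S_Q+C(\|\varepsilon\|+\|\varepsilon\|_q^q)$. By Lemma 3, the $s$-length of $I_n$ tends to infinity, and $\int\|\varepsilon\|_q^q\,ds\lesssim\int\|\varepsilon\|\,ds$. Hence
$$S_{I_n}(u_n)=\int\|Q+\varepsilon\|_q^q\,ds\le\int\big(S_Q+C\|\varepsilon\|\big)\,ds .$$
Let $\Omega=B^2+\omega_n^2>0$. Young's inequality and (4.2) give
$$S_Q+C\|\varepsilon\|\le S_Q\,\frac{\Omega+c\|\varepsilon\|^2}\Omega+C'\Omega\le-B_s\Big(\frac{S_Q}{B^2+\omega_n^2}+C'\Big),$$
with $C'$ independent of $\beta$ and $n$. Integrating in $s$,
$$S_{I_n}(u_n)\le\frac{2S_Q}{\omega_n}\arctan\frac{\beta_n}{\omega_n}+2C'\beta_n=\frac{\pi S_Q}{\omega_n}-\frac{2S_Q}\beta+2C'\beta+o(1).$$

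The two remaining time intervals contribute exactly $2S_Q/\beta$. Moreover, $\pi S_Q/\omega_n=C_d\delta_n^{-1/2}+O(\delta_n^{1/2})$. So the upper limit in (6.1) is at most $2C'\beta$. Letting $\beta\to0$ proves (6.1).

### Lower bound

Let $u$ be the solution with data $(1-\delta/M(Q))^{1/2}Q$. It is even in $x$. By (A), its energy is $E_0=\delta/2+O(\delta^2)$. The virial identity gives
$$\mathcal V(t):=\|xu(t)\|^2=\mathcal V_0+8E_0t^2,\qquad\mathcal V_0\le\Gamma .$$
Put $\tilde u=e^{-i\mathcal V'|x|^2/(8\mathcal V)}u$. Since $\mathcal V'=4\operatorname{Im}\int\bar u\,x\cdot\nabla u$, we have $E(\tilde u)=E_0-(\mathcal V')^2/(32\mathcal V)$. Therefore
$$E(\tilde u(t))\,\|x\tilde u(t)\|^2=E_0\mathcal V_0\qquad\text{for all }t. \tag{6.2}$$
The left side is invariant under mass-preserving rescaling.

By (6.2) and the uncertainty principle, $0\le E(\tilde u)\lesssim\delta\|\nabla\tilde u\|^2$. So by (A), a rescaling and phase rotation of $\tilde u(t)$ has the form $v=Q+\varepsilon$, with $\|\varepsilon\|_{H^1}\to0$ as $\delta\to0$, uniformly in $t$. No translation is needed because $\tilde u$ is even.

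By the implicit function theorem, we can adjust the scale and the phase so that $(\varepsilon_1,|y|^2Q)=(\varepsilon_2,Q)=0$. Evenness gives $(\varepsilon_1,yQ)=0$. Then
$$\|yv\|^2=\Gamma+\|y\varepsilon\|^2\ge\mathcal V_0,$$
so (6.2) gives $E(v)\le E_0\le\delta/2+C\delta^2$.

On the other hand, expanding $E+\frac12M$ at its critical point $Q$ gives
$$E(v)=\frac\delta2+\frac12(L\varepsilon,\varepsilon)+o(\|\varepsilon\|_{H^1}^2).$$
By (2.2) and (3.2), we conclude that $\|\varepsilon\|_{H^1}\lesssim\delta$. Hence, by scale invariance,
$$\mathcal V(t)\,\|u(t)\|_q^q=\|yv\|^2\|v\|_q^q\ge\Gamma S_Q(1-C\delta).$$
Integrating in time,
$$S(u)\ge\Gamma S_Q(1-C\delta)\int_{\mathbb R}\frac{dt}{\mathcal V_0+8E_0t^2}=\frac{\pi\Gamma S_Q(1-C\delta)}{\sqrt{8E_0\mathcal V_0}}\ge\frac{C_d}{\sqrt\delta}-C\sqrt\delta .$$
Together with (6.1), this proves Theorem 1. ∎
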